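\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\renewcommand{\k}{\Bbbk}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathbb O}
\newcommand{\bG}{\mathbf G}
\newcommand{\bB}{\mathbf B}
\newcommand{\bT}{\mathbf T}
\newcommand{\bP}{\mathbf P}
\newcommand{\bM}{\mathbf M}
\newcommand{\bU}{\mathbf U}
\newcommand{\bH}{\mathbf H}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fq}{\mathfrak q}
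\newcommand{\sA}{\mathcal A}
\newcommand{\sC}{\mathcal C}
\newcommand{\sD}{\mathcal D}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sL}{\mathcal L}
\newcommand{\sN}{\mathcal N}
\newcommand{\sO}{\mathscr O}
\newcommand{\sS}{\mathcal S}
\newcommand{\sU}{\mathcal U}
\newcommand{\sW}{\mathcal W}
\newcommand{\sZ}{\mathscr Z}
\newcommand{\tg}{\widetilde{\mathfrak g}}
\newcommand{\tN}{\widetilde{\mathcal N}}
\newcommand{\tFl}{\widetilde{\mathrm{Fl}}}
\newcommand{\I}{\mathrm I}
\newcommand{\semi}{{\frac{\infty}{2}}}
\newcommand{\ex}{\mathrm{ext}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Shv}{\mathsf{Shv}}
\newcommand{\PP}{\mathsf P}
\newcommand{\HH}{\mathsf H}
\newcommand{\Db}{D^{\mathrm b}}
\newcommand{\pD}{{}^{\mathrm p}\!D}
\newcommand{\pH}{{}^{\mathrm p}\!H}
\DeclareMathOperator{\Hom}{Hom}
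\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Perv}{Perv}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\fmod}{mod}
\DeclareMathOperator{\Free}{Free}
\DeclareMathOperator{\oblv}{oblv}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Semiinfinite sheaves and nilpotent Frobenius characters]{Parabolic semiinfinite sheaves and nilpotent Frobenius characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that parabolic semiinfinite perverse sheaves on affine flag varieties give geometric models for representations of the Langlands dual Lie algebra with an arbitrary nilpotent Frobenius character. The semiinfinite parahoric subgroup to be used is determined by the Bala--Carter datum of the character. For characters of standard Levi form, this gives a precise version and a proof of a conjecture of Bezrukavnikov--Losev, in the setting proposed by Riche--Situ. The main step is a Langlands dual description of the quarterinfinite perverse t-structure in terms of perverse coherent bimodules, for coefficients of characteristic $0$ or larger than the Coxeter number (with two primes excluded).
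\end{abstract}

\maketitle
{\small\setcounter{tocdepth}{1}\tableofcontents}

\section{Introduction}

\subsection{Geometric models for representations of Lie algebras}

According to predictions of Lusztig and Finkelberg--Mirkovi\'c \cite{FM}, modular representations of a semisimple Lie algebra should be described by perverse sheaves on a semiinfinite flag variety of the dual group. These predictions concern the zero Frobenius character. For nonzero nilpotent characters, Bezrukavnikov and Losev \cite[\S 8.11]{BL} conjectured that the relevant space is a ``quarterinfinite'' flag variety, but no suitable sheaf theory on that space was available.

Building on \cite{Ga,ADR}, Riche and Situ \cite{RS} have attached to each pair $L\subset J$ of sets of simple reflections a category of parabolic semiinfinite sheaves with a perverse t-structure. They proposed in \cite[\S 1.4]{RS} that the case $L=\varnothing$ is the right setting for this conjecture. We show that it is, and that the second parameter $L$ accounts for all the remaining nilpotent characters.

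\subsection{Statement}
\label{ss:statement}

Let $G\supset B\supset T$ be a semisimple group of adjoint type over $\overline{\mathbb F}_p$, with a Borel subgroup and a maximal torus. Let $\Phi^+$ be its positive roots and $(W,S)$ its Weyl group, and set $\Lambda=X_*(T)$, $W_\ex=W\ltimes\Lambda$. The coefficient field $\k$ is $\overline{\mathbb Q}_\ell$ or $\overline{\mathbb F}_\ell$, with $\ell\neq p$. In the second case we assume, as in \cite{BR2}, that $\ell$ exceeds the Coxeter number of each simple factor, and that $\ell\neq19$, resp.~$\ell\ne31$, if there is a factor $E_7$, resp.~$E_8$.

Fix $L\subset J\subset S$. Let $P_J=M_J\ltimes U_J$ be the standard parabolic subgroup of type $J$. Let $\I^\semi_{L\subset J}$ be the product of the loop group $\sL U_J$ with the parahoric subgroup of type $L$ in $\sL M_J$. It acts on the enhanced affine flag variety $\tFl=\sL G/\I_{\mathrm u}$. We consider the category of constructible objects defined in \cite[\S 5.4]{RS}, and its perverse heart
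\[
\PP_{L\subset J}=\Shv_\omega\bigl(\I^\semi_{L\subset J}\backslash\tFl\bigr)^\heartsuit .
\]
We also consider the category $\HH_{L\subset J}$ of \emph{Hecke sheaves} of finite length (Definition~\ref{def:Hecke}). A Hecke sheaf is an ind-object $\sF$ of $\PP_{L\subset J}$ together with compatible splittings of the highest weight arrows in the convolutions of $\sF$ with central sheaves.

For $\sF\in\PP_{L\subset J}$ and $x\in W_\ex$, let $c_x(\sF)$ be the coefficient of the standard object labelled by $x$ in the class of $\sF$, regarded as an object of $\PP_{\varnothing\subset J}$. Up to sign this is the Euler characteristic of a stalk, and it vanishes for almost all $x$. Let $\eta$ be the sum of the roots in $\Phi^+\smallsetminus\Phi_J^+$. We call $\sF$ \emph{negligible} if
\begin{equation}
\label{eq:negligible}
\sum_{x\in W_\ex}c_x(\sF)\,t^{\langle x(\mu),\eta\rangle}\prod_{\alpha\in\Phi_L^+}\langle x(\mu),\alpha\rangle=0
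\quad\text{in $\Z[t^{\pm1}]$, for all $\mu\in\Lambda$},
\end{equation}
where $(t_\lambda w)(\mu)=\lambda+w\mu$. A Hecke sheaf is negligible if its underlying ind-object is a filtered colimit of negligible objects.

Let $\bG\supset\bB\supset\bT$ be the dual group over $\k$, with its \emph{positive} Borel subgroup. Let $\bP=\bM\ltimes\bU$ and $\bP_L=\bM_L\ltimes\bU_L$ be the standard parabolic subgroups of types $J$ and $L$. Lie algebras are denoted by Gothic letters. The group $\bP_L\cap\bM$ has an open orbit in $\fv:=\fu_L\cap\fm$. We fix a point $e$ of this orbit and denote its stabilizer by $\bZ$. By the Bala--Carter theorem \cite[\S 4]{Ja}, every nilpotent element of $\fg$ is conjugate to such an $e$, for a pair $L\subset J$ such that $\bZ$ is the full centralizer of $e$ in $\bM$.

Let $A$ be the noncommutative Grothendieck--Springer resolution of \cite{BM}, which is an $\sO(\fg)$-algebra. We write $A_Y$ for its restriction to a closed subscheme $Y\subset\fg$, and $\fmod^{\bH}(A_Y)$ for finitely generated $\bH$-equivariant modules.

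If $\operatorname{char}\k=\ell$, let $\dot G$ be the group whose Frobenius twist is $\bG$, and let $\sU$ be the enveloping algebra of its Lie algebra. An invariant form identifies the Frobenius center of $\sU$ with $\sO(\fg)$. Thus $\sU_e$ is the reduced enveloping algebra with Frobenius character $e$. For a smooth subgroup $\bH\subset\bG$ preserving $Y$, let $\dot H\subset\dot G$ be the subgroup with Frobenius twist $\bH$. We denote by $\fmod_0(\sU_Y,\dot H)$ the category of finitely generated $\dot H$-equivariant $\sU_Y$-modules on which the two actions of $\mathrm{Lie}(\dot H)$ agree, and whose generalized Harish-Chandra character is that of the trivial module.

\begin{thm}
\label{thm:main}
The negligible objects form Serre subcategories, and there are equivalences of abelian categories
\[
\PP_{L\subset J}/\PP^{\mathrm{neg}}_{L\subset J}\simeq\fmod^{\bZ\bU}(A_{e+\fu}),
\qquad
\HH_{L\subset J}/\HH^{\mathrm{neg}}_{L\subset J}\simeq\fmod^{\bZ}(A_e).
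\]
If $\operatorname{char}\k=\ell$, they give equivalences
\[
\PP_{L\subset J}/\PP^{\mathrm{neg}}_{L\subset J}\simeq\fmod_0(\sU_{e+\fu},\dot Z\dot U),
\qquad
\HH_{L\subset J}/\HH^{\mathrm{neg}}_{L\subset J}\simeq\fmod_0(\sU_e,\dot Z).
\]
\end{thm}

The category $\fmod_0(\sU_{e+\fu},\dot Z\dot U)$ is a modular category $\mathcal O$, in which the Frobenius character is prescribed on a parabolic subalgebra. A Hecke structure fixes the Frobenius character completely.

The setting of the Bezrukavnikov--Losev conjecture, as described in \cite[\S 1.4]{RS}, is $L=\varnothing$. There $e$ has standard Levi form, and we also obtain a triangulated statement (Corollary~\ref{cor:derived}). Some quotient is unavoidable: for $L=\varnothing$ and $J=S\neq\varnothing$ there are infinitely many simple perverse sheaves and finitely many simple modules. The original conjecture leaves its category of sheaves undefined, and we do not compare our categories with other possible definitions.

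We deduce Theorem~\ref{thm:main} from a description of the full categories. Let $\sN_J$ be the nilpotent cone of $\fm$, and let $\bar A_J$ be its noncommutative Springer resolution.

\begin{thm}
\label{thm:dual}
Equip the derived categories below with the perverse coherent t-structure of middle perversity relative to $\sN_J$ (see \S\ref{ss:perverse-modules}).
\begin{enumerate}
\item There is a t-exact equivalence of triangulated categories
\[
\Shv_\omega\bigl(\I^\semi_{\varnothing\subset J}\backslash\tFl\bigr)\simeq
\Db\fmod^{\bP}\bigl(A_\fp\otimes_{\sO(\fm)}\bar A_J^\op\bigr).
\]
\item The category $\HH_{\varnothing\subset J}$ is equivalent to the heart of
$\Db\fmod^{\bM}\bigl(A_\fm\otimes_{\sO(\fm)}\bar A_J^\op\bigr)$.
\end{enumerate}
\end{thm}

\subsection{Contents}

Section~\ref{sec:prelim} states the results we take from the literature. The proof then has four steps.
\begin{enumerate}
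\item The nonpositive part of the t-structure for $J$ is obtained from that for $\varnothing$ by applying positive braids of $\bM$. This leads to Theorem~\ref{thm:dual}(1); see Section~\ref{sec:perv}.
\item Parahoric equivariance forces support over the closure of $\bM\cdot e$, and over this orbit the perverse t-structure becomes the tautological one; see Section~\ref{sec:parahoric}.
\item A Hecke structure amounts to base change from $\fp/\bP$ to $\fm/\bM$; see Section~\ref{sec:Hecke}.
\item An equivariant Morita equivalence relates $A$ to $\sU$; see Section~\ref{sec:Lie}.
\end{enumerate}

\subsection{Relation to earlier work}

Our main input is Bezrukavnikov's equivalence \cite{Be} and its modular version \cite{BR2}. With the Raskin equivalence of \cite{RS} it gives the functor in Theorem~\ref{thm:dual}(1), so the content of that statement is t-exactness.

Its two extreme cases have been studied before. For $J=S$ see \cite{BM,Be}, and \cite{BR2,Lo} in positive characteristic. For $J=\varnothing$ and $\operatorname{char}\k=0$ it is Bezrukavnikov--Lin's description \cite{BLin} of the ``new'' t-structure of Frenkel--Gaitsgory \cite{FG}. We borrow the use of braid positivity from \cite{BM,BLin}. The papers \cite{FG,BLin} also recover $A_e$-modules, by base change to a chosen point of the Springer resolution. In Theorem~\ref{thm:main} the element $e$ does not enter the definition of the geometric side.

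For $J=S$ and $e$ distinguished, Theorem~\ref{thm:main} is essentially due to Bezrukavnikov--Losev \cite{BL} in characteristic $0$. The twisted restriction functor in Lemma~\ref{lem:CL} comes from their paper. They treat other $e$ at the level of Grothendieck groups, for $\ell\gg0$.

For $L=J$ we have $e=0$, and no nonzero object is negligible. The statement about $\PP_{J\subset J}$ is then the abelian form of an equivalence expected in \cite[\S 1.4]{RS}, where a proof by Fiebig, Gruber and Situ is announced. Our Hecke sheaves are modelled on those used for the zero Frobenius character in \cite{ABBGM,AR} (see also \cite{Za}), and on the Drinfeld--Pl\"ucker formalism of \cite{Ga}.

\section{Affine braid group and coherent sheaves}
\label{sec:prelim}

All functors between derived categories are derived. We write $D^{\le0}$, $D^{\ge0}$ and $H^i$ for the tautological t-structure. The results of \S\S\ref{ss:tilting}--\ref{ss:equivalence} hold for reductive $\bG$ with simply connected derived subgroup, and we will also apply them to $\bM$.

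\subsection{Braid groups}

We use the Coxeter structure of \cite[\S 2.2]{RS}, whose length function is
\begin{equation}
\label{eq:length}
|t_\lambda w|=\sum_{\substack{\alpha\in\Phi^+\\ w^{-1}\alpha>0}}|\langle\lambda,\alpha\rangle|
+\sum_{\substack{\alpha\in\Phi^+\\ w^{-1}\alpha<0}}|1+\langle\lambda,\alpha\rangle| .
\end{equation}
Let $\Br$ be the braid group of $W_\ex$, with canonical generators $\sigma_x$. Set $\delta_x=(\sigma_{x^{-1}})^{-1}$. Let $\Br^+$ be the monoid generated by the $\sigma_s$, where $s$ runs over all simple reflections, finite or affine. There is a homomorphism $\lambda\mapsto\theta_\lambda$ from $\Lambda$ to $\Br$ such that $\theta_\lambda=\delta_{t_\lambda}$ for $\lambda$ dominant and $\theta_\lambda=\sigma_{t_\lambda}$ for $\lambda$ antidominant.

Define $|\cdot|_J$, $\Br_J$, $\Br_J^+$, $\sigma^J_y$ and $\delta^J_y$ in the same way for $W_{J,\ex}=W_J\ltimes\Lambda$. The Bernstein presentation gives a homomorphism $\Br_J\to\Br$ matching the elements $\sigma_s$ ($s\in J$) and $\theta_\lambda$. We omit it from the notation. Let $\Lambda_J^0\subset\Lambda$ be the sublattice orthogonal to $\Phi_J$. For $\mu\in\Lambda^0_J$, the element $\theta_\mu=\delta^J_{t_\mu}$ is central in $\Br_J$.

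\begin{lem}
\label{lem:braid}
Let $y=t_\lambda v\in W_{J,\ex}$.
\begin{enumerate}
\item If $\langle\lambda,\alpha\rangle\ge0$ for all $\alpha\in\Phi^+\smallsetminus\Phi_J^+$, then $\delta^J_y=\delta_y$ in $\Br$.
\item There exist $u,v'\in W_J$ and $\lambda'\in\Lambda$ such that $\delta^J_y=\sigma_u\theta_{\lambda'}\delta_{v'}$ in $\Br_J$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The elements satisfying the hypothesis form a union of double cosets for $W_J$. For these elements \eqref{eq:length} gives $|y|=|y|_J+\langle\lambda,\eta\rangle$, and the last term is constant on each double coset. Multiplication by $s\in J$ on either side therefore changes $\delta_y$ and $\delta_y^J$ by the same factor. Each of these double cosets contains a dominant translation, for which the claim holds by definition.

(2) Let $z=t_{\lambda'}v'=u^{-1}y$ be the longest element of $W_Jy$ for $|\cdot|_J$. Then $|z|_J=|u|+|y|_J$, so $\delta^J_z=\sigma_u^{-1}\delta^J_y$. Maximality forces $\lambda'$ to be dominant for $\Phi_J$, so $\delta^J_z=\theta_{\lambda'}\delta_{v'}$.
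\end{proof}

\subsection{The tilting bundle}
\label{ss:tilting}

Let $\fn$ be the nilradical of $\fb$ and $\sN$ the nilpotent cone. Let $\pi$ denote the maps from $\tg=\bG\times^\bB\fb$ and $\tN=\bG\times^\bB\fn$ to $\fg$. The line bundle $\sO(\lambda)$ associated with the $\bB$-module $\k(\lambda)$ is ample when $\lambda$ is strictly antidominant. For $s\in S$, let $\pi_s:\tg\to\tg_s$ be the map to the partial Grothendieck resolution. The functor $R_s=\pi_s^*\pi_{s*}$ is self-adjoint.

By \cite{BR1}, $\Br$ acts on the derived categories of $\tg$ and $\tN$ through equivariant kernels over $\fg$. These actions are compatible with each other and with base change. The element $\theta_\lambda$ acts by $\sO(\lambda)\otimes(-)$. For $s\in S$ we have $\sigma_s\sO\simeq\sO$ and $\pi_*\sigma_s\simeq\pi_*$, and on $\tg$ there are triangles
\begin{equation}
\label{eq:triangles}
\mathrm{id}\to R_s\to\sigma_s,\qquad \sigma_s^{-1}\to R_s\to\mathrm{id}.
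\end{equation}

By applying affine reflection functors to $\sO$, Bezrukavnikov and Mirkovi\'c construct a $\bG$-equivariant vector bundle $\sE$ on $\tg$ with the following properties \cite[Theorem~1.5.1 and \S\S 2.3--2.5]{BM}. (Depending on conventions for $\Br$, it is their bundle or its dual.) Below, $R\Hom(\sE,-)$ always refers to nonequivariant morphisms.
\begin{enumerate}
\item[(E1)] $\sE$ is a tilting generator having $\sO$ as a direct summand, and $A=\End(\sE)$ is projective over $\sO(\fg)$.
\item[(E2)] $\sE$ is an iterated extension of objects $b\sO$ with $b\in\Br^+$, and also of objects $b^{-1}\sO$ with $b\in\Br^+$.
\item[(E3)] $R\Hom(\sE,b\sE)\in D^{\le0}$ for $b\in\Br^+$. For $s\in S$, $R_s\sE$ is nonequivariantly a summand of a sum of copies of $\sE$.
\end{enumerate}

\begin{lem}
\label{lem:estimate}
Let $K\in\Db\Coh(\tN)$ and let $\Omega\subset\sN$ be open. Assume that $R\Hom(\sE,K)\in D^{\le n}$ over $\Omega$. Then, over $\Omega$:
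\begin{enumerate}
\item $R\Hom(\sE,bK)\in D^{\le n}$ for $b\in\Br^+$;
\item $\delta_wK\in D^{\le n}$ for $w\in W$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from (E3) and the $\sO(\fg)$-linear isomorphism
\[
R\Hom(\sE,bK)\simeq R\Hom(\sE,K)\otimes^L_AR\Hom(\sE,b\sE).
\]
For (2), let $\lambda$ be a strictly antidominant element of the coroot lattice. By \eqref{eq:length} we have $|t_\lambda w|=|t_\lambda|-|w|$, so $\theta_\lambda\delta_w=\sigma_{t_\lambda w}\in\Br^+$. By (1) and (E1), $\pi_*(\sO(\lambda)\otimes\delta_wK)\in D^{\le n}$ over $\Omega$. We conclude by taking $\sO(\lambda)$ sufficiently ample.
\end{proof}

\subsection{Two realizations of the affine Hecke category}
\label{ss:equivalence}

Let $\sD$ be the constructible Iwahori-equivariant derived category of $\tFl$. Let $\widehat\sD$ be the completed monodromic affine Hecke category \cite{BY,BR2}. For $b\in\Br$, let $\nabla_b$ be the corresponding invertible object of the Iwahori-equivariant Hecke category, so that $\nabla_{\sigma_x}=\nabla_x$ and $\nabla_{\delta_x}=\Delta_x$. We use the same notation for its pullback to $\sD$, and write $\widehat\nabla_b$ for its free-monodromic version. Let $\widehat{\mathcal T}_s$ be the free-monodromic tilting object for $s\in S$, and let $\sZ:\Rep(\bG)\to\widehat\sD$ be the central functor.

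Set $\St=\tN\times_\fg\tg$. The superscript $\wedge$ on a scheme over $\fg$ denotes base change to the spectrum of the completion of $\sO(\ft/W)$ at $0$.

\begin{thm}[\cite{Be}, and \cite{BR2} if $\operatorname{char}\k=\ell$]
\label{thm:Be}
There are triangulated equivalences
\[
\Theta:\sD\xrightarrow{\sim}\Db\Coh^\bG(\St),\qquad
\widehat\Theta:\widehat\sD\xrightarrow{\sim}\Db\Coh^\bG\bigl((\tg\times_\fg\tg)^\wedge\bigr),
\]
the second one monoidal, with the following properties.
\begin{enumerate}
\item $\Theta(\nabla_b)$ is the restriction to $\St$ of the kernel of $b$.
\item The forgetful functor $\sD\to\widehat\sD$ corresponds to pushforward, and $\widehat\Theta$ sends $\widehat\nabla_b$ and $\widehat{\mathcal T}_s$ to the kernels of $b$ and $R_s$.
\item $\widehat\Theta\circ\sZ$ is isomorphic, as a monoidal functor, to the functor sending $V$ to the bundle $V\otimes\sO$ on the diagonal.
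\end{enumerate}
\end{thm}

The references put the Iwahori equivariance on the right. The two sides play symmetric roles, and the other differences of convention are absorbed by relabelling weights and conjugating by $\nabla_{w_0}$. Section~\ref{sec:perv} uses only property (1).

Let $\pr:\St\to\tN$ be the projection. Then $\pr_*\Theta(\nabla_b)\simeq b\sO_{\tN}$. If $x\in Wt_\lambda W$ with $\lambda$ antidominant, then $\sigma_x$ is obtained from $\theta_\lambda$ by multiplying on both sides by elements $\sigma_s^{\pm1}$ with $s\in S$. Hence
\begin{equation}
\label{eq:AJ}
\pi_*(\sigma_x\sO_{\tN})\simeq\pi_*\sO_{\tN}(\lambda).
\end{equation}
The next lemma is well known; we derive it from property (1).

\begin{lem}
\label{lem:OSt}
$\Theta^{-1}(\sO_\St)$ is an iterated extension of the objects $\Delta_w$, $w\in W$.
\end{lem}

\begin{proof}
With $x$ and $\lambda$ as in \eqref{eq:AJ}, we have
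\[
\Hom^\bullet(\sO_\St,\Theta\nabla_x)\simeq H^\bullet\bigl(\bB,\sO(\fn)\otimes\k(\lambda)\bigr).
\]
This is computed by the $\bT$-invariants in the Hochschild complex of the unipotent radical of $\bB$. The weights of that complex are obtained from $\lambda$ by subtracting positive roots of $\bG$. Since $\lambda$ is antidominant, the cohomology vanishes unless $\lambda=0$, in which case it is $\k$ in degree $0$. This determines the stalks of $\Theta^{-1}(\sO_\St)$ and gives the claim.
\end{proof}

We let kernels act on sheaves on $\tg$ by convolution, and identify $\tN/\bG$ with $\fn/\bB$. Since $\sE^\vee$ is also a tilting generator, we obtain an equivalence
\[
\Psi:\sD\xrightarrow{\sim}\Db\fmod^\bB(A_\fn),\qquad \Psi(\sF)=\Theta(\sF)\star\sE .
\]
For $b,b'\in\Br$ it satisfies
\begin{equation}
\label{eq:Psi}
\Psi(\nabla_b)\simeq b(\sE|_{\tN}),\qquad b\,\Psi(\nabla_{b'})\simeq\Psi(\nabla_{bb'}).
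\end{equation}

\section{Perverse t-structure}
\label{sec:perv}

\subsection{Generators}

We use the following results of \cite{RS}.
\begin{enumerate}
\item[(R1)] The Raskin equivalence identifies $\Shv_\omega(\I^\semi_{L\subset J}\backslash\tFl)$ with the constructible $\I_L$-equivariant derived category of $\tFl$, where $\I_L\subset\sL G$ is the parahoric subgroup of type $L$. It commutes with the functor $\oblv$ forgetting from $L$ to $\varnothing$, and $\oblv$ is t-exact (Proposition~4.1, Lemmas~5.1 and~5.5).
\end{enumerate}
In particular, the case $L=\varnothing$ gives a t-structure $(\sD_J^{\le0},\sD_J^{\ge0})$ on $\sD$. For $J=S$ it is the usual perverse t-structure.
\begin{enumerate}
\item[(R2)] The standard objects are perverse. For $L=\varnothing$ they correspond to $\sW^J_x=\nabla_{\theta_{-\mu}\delta_{t_\mu x}}$, where $\mu\in\Lambda_J^0$ is large on $\Phi^+\smallsetminus\Phi^+_J$ (Lemma~5.3, Proposition~4.6).
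\item[(R3)] An object $\sF$ lies in $\sD_J^{\le0}$ if and only if $\nabla_{\theta_\nu}\star\sF\in\sD_S^{\le0}$ for all $\nu\in\Lambda_J^0$ (Proposition~5.6).
\end{enumerate}
The t-structure is generated by the compact objects $\sW_x^J$. Thus $\sD_J^{\le0}$ is the closure of their nonnegative shifts under extensions and direct summands. We write $\sW_x=\sW^\varnothing_x$ for the usual Wakimoto sheaves. They are perverse in the usual sense, and $\sW_{t_\lambda w}=\nabla_{\theta_\lambda\delta_w}$. Recall also that convolution with $\nabla_x$ on either side is right t-exact for the usual perverse t-structure.

\begin{prop}
\label{prop:generators}
Let $x\in W_\ex$.
\begin{enumerate}
\item We have $\sW^J_x\simeq\nabla_u\star\sW_{x'}$ for some $u\in W_J$ and $x'\in W_\ex$.
\item We have $\nabla_b\star\sW_x\in\sD_J^{\le0}$ for all $b\in\Br_J^+$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Write $x=yw$ with $y\in W_{J,\ex}$ and $w\in W$ minimal in $W_Jw$. For $\mu$ as in (R2), formula \eqref{eq:length} gives $|t_\mu yw|=|t_\mu y|+|w|$. By Lemma~\ref{lem:braid},
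\[
\theta_{-\mu}\delta_{t_\mu x}=\theta_{-\mu}\delta^J_{t_\mu y}\delta_w=\delta^J_y\delta_w=\sigma_u\theta_{\lambda'}\delta_{v'w}.
\]

(2) By (R3) we have $\sW_x\in\sD_J^{\le0}$. It suffices to show that each $\sigma_y^J$ preserves $\sD_J^{\le0}$. Applying Lemma~\ref{lem:braid}(1) to $t_\mu y^{-1}$, with $\mu\in\Lambda_J^0$ large, we get $\sigma^J_y=\sigma_{yt_{-\mu}}\theta_\mu$. For $\nu\in\Lambda^0_J$ it follows that
\[
\theta_\nu\sigma_y^J=\sigma_y^J\theta_\nu=\sigma_{yt_{-\mu}}\theta_{\mu+\nu},
\]
and we conclude by (R3).
\end{proof}

\subsection{Perverse modules}
\label{ss:perverse-modules}

Let $\tN_J$ and $\sE_J$ be the Springer resolution and the tilting bundle for $\bM$, and set $\bar A_J=\End(\sE_J|_{\tN_J})$. Let $(\fq,\bH)$ be one of the pairs $(\fp,\bP)$, $(\fp,\bM)$, $(\fm,\bM)$. We set
\[
\sC(\fq,\bH)=\Db\Mod^{\bB\cap\bH}(A_{\fn\cap\fq}),
\]
where $\Mod$ denotes all equivariant modules. An object is called \emph{finitely generated} if its cohomology is.

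Using the projection $\fq\to\fm$, we have
\[
(\fn\cap\fq)/(\bB\cap\bH)=(\tN_J\times_\fm\fq)/\bH .
\]
So $\Br_J$ acts on $\sC(\fq,\bH)$ by base change, and $\Gamma_J:=R\Hom(\sE_J,-)$ is an equivalence
\begin{equation}
\label{eq:GammaJ}
\sC(\fq,\bH)\xrightarrow{\sim}\Db\Mod^\bH\bigl(A_\fq\otimes_{\sO(\fm)}\bar A_J^\op\bigr)
\end{equation}
which matches the finitely generated objects. For $(\fp,\bP)$ the action of $\Br_J$ is the restriction of that of $\Br$. Indeed $\tg/\bG=(\widetilde\fm\times_\fm\fp)/\bP$, and for $s\in J$ the map $\pi_s$ is the flat base change of its counterpart for $\bM$.

We may push an object $N$ of $\sC(\fq,\bH)$ forward to $\tN_J$ and retain only the $\bM$-equivariance. This operation is conservative, is exact for the tautological t-structures, and commutes with $\Br_J$ and $\Gamma_J$. The result splits into \emph{weight components} $N^{(k)}$ for the central cocharacter $\eta$ of $\bM$. The weights of $\eta$ on $\fu$ are positive. Hence, if $N$ is finitely generated, each $N^{(k)}$ lies in $\Db\Coh^\bM(\tN_J)$.

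Let $Y_i\subset\sN_J$ be the union of the orbits of codimension at least $2i$. We define
\begin{align*}
N\in\pD^{\le0}&\iff H^i(\Gamma_JN)\text{ is supported on $Y_i$ for all $i$},\\
N\in\pD^{\ge0}&\iff R\Gamma_{Y_i}(\Gamma_JN)\in D^{\ge i}\text{ for all $i$}.
\end{align*}
We use the same notation for these conditions on a complex of $\sO(\sN_J)$-modules. They define a t-structure, called perverse; see \cite{Ka,AB}. The truncation ${}^{\mathrm p}\tau^{>0}$ of a complex $K$ is obtained by replacing $K$ with the cone of $\tau^{\le i}R\Gamma_{Y_i}K\to K$, successively for $i=0,1,\dots$. This construction respects any additional algebra action and equivariance.

By \cite{AB}, the perverse t-structure restricts to $\Db\Coh^\bM(\sN_J)$, with a heart of finite length. The same therefore holds for the finitely generated objects of $\sC(\fm,\bM)$.

The Springer map is semismall, so its fibers over $\sN_J\smallsetminus Y_{i+1}$ have dimension at most $i$. It follows that on $\sC(\fq,\bH)$ we have
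\begin{equation}
\label{eq:compare}
D^{\le0}\subset\pD^{\le0},\qquad\text{and hence}\qquad\pD^{\ge0}\subset D^{\ge0}.
\end{equation}
It also follows that $\pi^{-1}(Y_i)$ has codimension at least $i$ in the smooth variety $\tN_J$. Thus
\begin{equation}
\label{eq:line}
\pi_*\sO_{\tN_J}(\lambda)\in\pD^{\ge0}\quad\text{for all $\lambda\in\Lambda$.}
\end{equation}

The next lemma is a variant of the comparison of t-structures in \cite[\S 6]{BM}.

\begin{lem}
\label{lem:positive}
Let $K\in\Db\Coh^\bM(\tN_J)$. If $b^{-1}K\in D^{\ge0}$ for all $b\in\Br_J^+$, then $\Gamma_JK\in\pD^{\ge0}$.
\end{lem}

\begin{proof}
By (E2), $\Gamma_JK$ is an iterated extension of complexes $\pi_*(b^{-1}K)$ with $b\in\Br_J^+$. Each $b^{-1}K$ satisfies the hypothesis, so it suffices to prove that $\pi_*K\in\pD^{\ge0}$.

In the rest of this proof, $\Theta$ and $\pr$ refer to the group $\bM$. The map $\pr$ is a Tor-independent base change of $\widetilde\fm\to\fm$. Hence $\pr^!=\pr^*$, and $\pr_*\pr^*K$ is a sum of $\#W_J$ copies of $K$. For $y\in W_{J,\ex}$, Lemma~\ref{lem:braid}(2) gives $\delta_y^J\sO\simeq\sigma_u\sO(\lambda')$ with $u\in W_J$. So for $n>0$,
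\[
\Hom(\Theta\Delta_y[n],\pr^*K)=\Hom(\delta^J_y\sO[n],K)=\Hom(\sO(\lambda')[n],\sigma_u^{-1}K)=0.
\]
Thus $\Theta^{-1}\pr^*K$ lies in nonnegative perverse degrees. It is therefore an iterated extension of objects $\nabla_y[-n]$ with $n\ge0$. Consequently $\pi_*K$ is a summand of an iterated extension of objects $\pi_*(\sigma_y^J\sO)[-n]$ with $n\geq 0$. These lie in $\pD^{\ge0}$ by \eqref{eq:AJ} and \eqref{eq:line}.
\end{proof}

\subsection{The comparison theorem}

In view of (R1) and \eqref{eq:GammaJ}, the following statement is Theorem~\ref{thm:dual}(1). It also shows that perverse truncation preserves finite generation in $\sC(\fp,\bP)$.

\begin{thm}
\label{thm:texact}
The functor $\Psi:\sD\to\sC(\fp,\bP)$ sends $\sD_J^{\le0}$ into $\pD^{\le0}$ and $\sD_J^{\ge0}$ into $\pD^{\ge0}$.
\end{thm}

\begin{proof}
\emph{Step 1.} Assume that $J=\varnothing$, so that the perverse t-structure on the target is the tautological one. By \eqref{eq:Psi} and Lemma~\ref{lem:estimate}(2),
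\[
\Psi(\sW_{t_\lambda w})\simeq\sO(\lambda)\otimes\delta_w(\sE|_{\tN})\in D^{\le0}.
\]
This proves right t-exactness.

\emph{Step 2.} Let $\sF\in\sD_\varnothing^{\ge0}$. By (E2), $\Psi(\sF)$ is an iterated extension of the complexes
\[
K_b=\Theta(\sF)\star b^{-1}\sO\in\Db\Coh^\bB(\fn),\qquad b\in\Br^+ .
\]
Using the left and right actions of $\Br$ on kernels, we have
\[
\Hom(\sO(\lambda)[n],K_b)\simeq\Hom\bigl(\theta_\lambda\,\sO_\St\,b\,[n],\Theta\sF\bigr).
\]
By Lemma~\ref{lem:OSt}, $\theta_\lambda\sO_\St b$ is an iterated extension of the objects $\Theta(\nabla_{\theta_\lambda\delta_wb})$, $w\in W$. By (R3) and right t-exactness of $(-)\star\nabla_b$, each $\nabla_{\theta_\lambda\delta_wb}$ lies in $\sD_\varnothing^{\le0}$. So the space above vanishes for all $n>0$ and all $\lambda$. The lowest nonzero cohomology module of $K_b$ contains a $\bB$-eigenvector, so this forces $K_b\in D^{\ge0}$. The theorem is now proved for $J=\varnothing$.

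\emph{Step 3.} Let $J$ be arbitrary. By Step 1 and \eqref{eq:compare} we have $\Psi(\sW_{x'})\in\pD^{\le0}$. Apply Lemma~\ref{lem:estimate}(1) for $\bM$ to the weight components of this object, with $\Omega=\sN_J\smallsetminus Y_{i+1}$ and $n=i$. We obtain that $\sigma_u\Psi(\sW_{x'})\in\pD^{\le0}$ for $u\in W_J$. By Proposition~\ref{prop:generators}(1) and \eqref{eq:Psi}, this gives right t-exactness.

\emph{Step 4.} Let $\sF\in\sD_J^{\ge0}$ and $b\in\Br_J^+$. By \eqref{eq:Psi} and Proposition~\ref{prop:generators}(2), for $x\in W_\ex$ and $n>0$ we have
\[
\Hom\bigl(\Psi(\sW_x)[n],b^{-1}\Psi(\sF)\bigr)\simeq\Hom(\nabla_b\star\sW_x[n],\sF)=0 .
\]
By Step 2, $b^{-1}\Psi(\sF)\in D^{\ge0}$. Lemma~\ref{lem:positive} therefore applies to each weight component of $\Psi(\sF)$, and shows that $\Psi(\sF)\in\pD^{\ge0}$.
\end{proof}

\section{Parahoric equivariance and negligible objects}
\label{sec:parahoric}

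\subsection{Parahoric equivariance}

Let $\sC_L(\fq,\bH)\subset\sC(\fq,\bH)$ be the full subcategory of objects which, after pushforward to $\widetilde\fm$, are killed by $R_s$ for all $s\in L$. Let $\Perv_L(\fq,\bH)$ be the category of its perverse objects. Let $\check\rho\in\Lambda$ be the half sum of the positive coroots.

\begin{lem}
\label{lem:oblv}
The functor $\Psi\circ\oblv$ identifies $\PP_{L\subset J}$ with the category of finitely generated objects in $\Perv_L(\fp,\bP)$.
\end{lem}

\begin{proof}
The functor $\widehat{\mathcal T}_s\star(-)$ is t-exact for the usual perverse t-structure, and it kills the simple object $\mathrm{IC}_x$ if and only if $sx<x$. Hence the common kernel $\sD'\subset\sD$ of these functors for $s\in L$ is the triangulated subcategory generated by the image of $\oblv$. By Theorem~\ref{thm:Be}(2), $\Psi(\sD')$ consists of the finitely generated objects of $\sC_L(\fp,\bP)$. By Theorem~\ref{thm:texact}, it remains to identify $\PP_{L\subset J}$ with $\sD'\cap\PP_{\varnothing\subset J}$.

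Let $\mathrm{Av}_*$ be the right adjoint of $\oblv$. The flag variety $\I_L/\I$ is connected and has only even cohomology. So the cone of $\sF\to\mathrm{Av}_*\oblv\sF$ is an iterated extension of objects $\sF[-2k]$ with $k\ge1$. On $\PP_{L\subset J}$, the exact functor $\oblv$ is therefore bijective on $\Hom$ and $\mathrm{Ext}^1$. Its image in $\PP_{\varnothing\subset J}$ is thus stable under kernels, cokernels and extensions. The complexes whose perverse cohomology lies in this image form a triangulated subcategory, which must be $\sD'$.
\end{proof}

\begin{lem}
\label{lem:CL}
The category $\sC_L(\fq,\bH)$ is stable under tautological and perverse truncations. Restriction followed by tensor product with $\k(\check\rho)$ identifies
\[
\Mod^{\bP_L\cap\bH}(A_{\fu_L\cap\fq})
\]
with its tautological heart.
\end{lem}

\begin{proof}
Since $R_s$ is self-adjoint, we have $R_sN=0$ if and only if
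\begin{equation}
\label{eq:rho}
\varrho_s(N):=R\Hom(R_s\sE_J,N)
\end{equation}
vanishes. By (E3), as a complex of $\sO(\sN_J)$-modules, $\varrho_s(N)$ is a summand of a sum of copies of $\Gamma_JN$. So $\varrho_s$ is t-exact for the perverse t-structures, and its kernel is stable under perverse truncation.

Write $\bB'\subset\bP'_s\subset\bP'_L$ for the intersections with $\bH$ of $\bB$ and of the parabolic subgroups of types $\{s\}$ and $L$. The condition $R_sN=0$ says that $R\Ind_{\bB'}^{\bP'_s}N=0$. This functor has cohomological dimension $1$, so it kills $N$ if and only if it kills each $H^i(N)$.

Now let $N$ be a module, and set $N'=N\otimes\k(-\check\rho)$. A quasi-coherent sheaf on $\mathbb P^1$ has no cohomology exactly when it is a sum of copies of $\sO(-1)$. Thus $R_sN=0$ if and only if $N'$ extends to a $\bP'_s$-module. If this holds for all $s\in L$, then $N'$ extends to $\bP'_L$. Indeed, $\Ind_{\bB'}^{\bP'_L}$ is the composition of the functors $\Ind_{\bB'}^{\bP'_s}$ along a reduced expression for the longest element $w_L$ of $W_L$.

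Restriction from $\bP'_L$ to $\bB'$ is fully faithful. Hence the action map $A\otimes N'\to N'$ is $\bP'_L$-equivariant, as are all morphisms between such modules. In particular, the space of linear forms on $\fg$ that annihilate $N'$ is $\bP'_L$-stable. The largest $\bP'_L$-stable subspace of $\fn\cap\fq$ is $\fu_L\cap\fq$, so $N'$ is a module over $A_{\fu_L\cap\fq}$.
\end{proof}

\subsection{Restriction to the Richardson orbit}

In this subsection $(\fq,\bH)$ is $(\fp,\bP)$ or $(\fm,\bM)$. Let $\OO=\bM\cdot e$ and $d=|w_L|$. By Richardson's theorem \cite[\S 4.9]{Ja}, $\OO$ has codimension $2d$ in $\sN_J$, its closure is $\bM\cdot\fv$, and $\OO\cap\fv$ is the open orbit of $\bP_L\cap\bM$. Under our assumptions on $\k$ the orbit map is separable, so $\OO\cap\fv\simeq(\bP_L\cap\bM)/\bZ$.

By Lemma~\ref{lem:CL}, objects of $\sC_L(\fq,\bH)$ are supported over $\overline\OO$. We call such an object a \emph{boundary object} if it vanishes over the open set
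\[
\Omega=\sN_J\smallsetminus(\overline\OO\smallsetminus\OO).
\]

\begin{prop}
\label{prop:generic}
Let $N\in\Perv_L(\fq,\bH)$ be finitely generated. Then $H^i(N)=0$ for $i<0$, and $H^i(N)$ is a boundary object for $i>0$.
\end{prop}

\begin{proof}
The first claim follows from \eqref{eq:compare}. Let $K$ be a weight component of $N$. The complex $\Gamma_JK$ is perverse and supported on $\overline\OO$, so it lies in $D^{\le d}$ over $\Omega$. By Lemma~\ref{lem:estimate}(2), $\delta_{w_L}K\in D^{\le d}$ over $\Omega$. On the other hand $R_sK=0$ for $s\in L$, so \eqref{eq:triangles} gives $\delta_{w_L}K\simeq K[-d]$ on $\widetilde\fm$. Hence $K\in D^{\le0}$ over $\Omega$.
\end{proof}

For $L=J$ we have $\Omega=\sN_J$, and we recover the t-exactness theorem \cite[Theorem~6.1]{RS} on $\tFl$, under our assumptions on $\k$.

\begin{cor}
\label{cor:quotient}
In the category of finitely generated objects of $\Perv_L(\fq,\bH)$, the boundary objects form a Serre subcategory. The quotient is equivalent to $\fmod^{\bZ\bU}(A_{e+\fu})$ for $(\fp,\bP)$, and to $\fmod^\bZ(A_e)$ for $(\fm,\bM)$.
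\end{cor}

\begin{proof}
The finitely generated objects of $\sC_L(\fq,\bH)$ carry two bounded t-structures, perverse and tautological. Denote their hearts by $\sA$ and $\sA'$. By Proposition~\ref{prop:generic}, restriction over $\Omega$ is t-exact from either of them to the tautological t-structure. So the boundary objects form Serre subcategories of $\sA$ and $\sA'$, and the functors
\[
H^0:\sA\to\sA',\qquad\pH^0:\sA'\to\sA
\]
are exact modulo boundary objects. By \eqref{eq:compare} there are natural maps $\pH^0H^0N\to N$ for $N\in\sA$, and $N'\to H^0\,\pH^0N'$ for $N'\in\sA'$. They are isomorphisms over $\Omega$. The two Serre quotients are therefore equivalent.

By Lemma~\ref{lem:CL}, the quotient of $\sA'$ is the category of $(\bP_L\cap\bH)$-equivariant coherent $A$-modules on the preimage of $\OO\cap\fv$ in $\fu_L\cap\fq$. This preimage is $\bP_L\times^{\bZ\bU}(e+\fu)$ in the first case, and $(\bP_L\cap\bM)/\bZ$ in the second.
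\end{proof}

\subsection{Negligible objects}

\begin{prop}
\label{prop:negligible}
An object $\sF\in\PP_{L\subset J}$ is negligible if and only if $\Psi(\sF)$ is a boundary object.
\end{prop}

\begin{proof}
Let $K\in\Db\Coh^\bB(\fn)$ be killed by $R_s$ for all $s\in L$. Lemma~\ref{lem:CL} also holds with $\sO(\fg)$ in place of $A$. So the weight components of $H^i(K)\otimes\k(-\check\rho)$ are equivariant coherent sheaves on $\fv$, and they are vector bundles on $\OO\cap\fv$. Set
\[
r(K)=\sum_{i,k}(-1)^i\operatorname{rank}_\fv\bigl(H^i(K)^{(k)}\bigr)\,t^k\in\Z(\!(t^{-1})\!).
\]
The Grothendieck group of $\Coh^\bB(\fn)$ has basis $[\sO(\lambda)]$, $\lambda\in\Lambda$. Define a linear map $\partial$ on it by
\[
\partial[\sO(\lambda)]=t^{\langle\lambda,\eta\rangle}\prod_{\alpha\in\Phi_L^+}\langle\lambda,\alpha\rangle .
\]

We claim that $r(K)=C\cdot\partial[K]$ for a fixed nonzero $C\in\mathbb Q(\!(t^{-1})\!)$. Both sides are additive. The Grothendieck group of $\Coh^{\bP_L}(\fu_L)$ is spanned by the classes $V\otimes\sO_{\fu_L}$, where $V$ is a Weyl module for $\bM_L$. So we may take $K=V\otimes\k(\check\rho)\otimes\sO_{\fu_L}$, with $V$ of highest weight $\nu$. The Koszul resolution and Weyl's character formula give
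\[
[K]=\sum_{w\in W_L}(-1)^{|w|}[\sO(w(\nu+\check\rho))].
\]
By Weyl's dimension formula, $\partial[K]$ is a fixed nonzero multiple of $t^{\langle\nu+\check\rho,\eta\rangle}\dim V$. The series $r(K)$ is the product of the same monomial with the graded dimension of $\sO(\fu)$. This proves the claim.

The class of $\nabla_b$ in the Grothendieck group of $\sD$ depends only on the image of $b$ in $W_\ex$. Hence $K_\mu:=\Theta(\sF)\star\sO(\mu)$ has class $\sum_xc_x(\sF)[\sO(x(\mu))]$. Condition \eqref{eq:negligible} therefore says that $r(K_\mu)=0$ for all $\mu$.

If $\Psi(\sF)$ is a boundary object, then the kernel $\Theta(\sF)$ vanishes over $\Omega$. So does each $K_\mu$, and $\sF$ is negligible. Conversely, assume that $\sF$ is negligible. The class $[\sE]$ is a combination of the classes $[\sO(\mu)]$, so $r(\Psi\sF)=0$. By Proposition~\ref{prop:generic} only $H^0$ contributes to this series. All the ranks therefore vanish, and $\Psi(\sF)$ is a boundary object.
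\end{proof}

Lemma~\ref{lem:oblv}, Corollary~\ref{cor:quotient} and Proposition~\ref{prop:negligible} give the first equivalence in Theorem~\ref{thm:main}. For $L=\varnothing$ it has a triangulated version.

\begin{cor}
\label{cor:derived}
Let $L=\varnothing$, so that $e$ is regular in $\fm$. The Verdier quotient of $\Shv_\omega(\I^\semi_{\varnothing\subset J}\backslash\tFl)$ by the complexes with negligible perverse cohomology is t-exactly equivalent to $\Db\fmod^{\bZ\bU}(A_{e+\fu})$.
\end{cor}

\begin{proof}
Under $\Psi$, these complexes form the kernel of restriction to the open subset $\bB\times^{\bZ\bU}(e+\fu)$ of $\fn$. Restriction to an open subset is a Verdier quotient functor, and here it is t-exact by Proposition~\ref{prop:generic}.
\end{proof}

\section{Hecke sheaves}
\label{sec:Hecke}

\subsection{Definition}

The forgetful functor $\sD\to\widehat\sD$ is fully faithful on $\PP_{\varnothing\subset J}$. Indeed, it has a left adjoint, given by $!$-averaging along $T$, and the fiber of the counit at $\sF$ is an iterated extension of objects $\sF[k]$ with $k\geq1$. We can thus regard $\PP_{L\subset J}$ as a full subcategory of $\widehat\sD$.

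For $V\in\Rep(\bG)$ and $\lambda\in\Lambda^0_J$, set
\[
V*\sF=\sZ(V)\star\sF,\qquad\sF\langle\lambda\rangle=\widehat\nabla_{\theta_\lambda}\star\sF .
\]
On semiinfinite sheaves the first operation is convolution with a central sheaf, and the second is normalized translation by $\lambda$ \cite[Lemma~4.5]{RS}. By Theorem~\ref{thm:Be}, they correspond under $\Psi$ to tensor product with $V$ and with $\k(\lambda)$, compatibly with the monoidal structure of $\sZ$. Tensor product with any $\bP$-module preserves $\Perv_L(\fp,\bP)$. Hence both operations preserve $\PP_{L\subset J}$, and they extend to ind-objects.

For $\lambda\in\Lambda_J^0$ dominant, let $V_\lambda$ be the induced $\bG$-module of highest weight $\lambda$. There are multiplication maps $m:V_\lambda\otimes V_\mu\to V_{\lambda+\mu}$, and highest weight vectors $v_\lambda$ with $v_\lambda v_\mu=v_{\lambda+\mu}$. By Theorem~\ref{thm:Be} and a comparison of weights,
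\[
\Hom\bigl(\widehat\nabla_{\theta_\lambda},\sZ(V_\lambda)\bigr)\simeq\bigl(V_\lambda\otimes\k(-\lambda)\otimes\sO(\fb^\wedge)\bigr)^\bB=v_\lambda\cdot\sO(\ft^\wedge).
\]
A generator of this module, the highest weight arrow, defines a subobject $\sF\langle\lambda\rangle\subset V_\lambda*\sF$. This subobject does not depend on the generator, and corresponds to $\k v_\lambda\otimes\Psi(\sF)$.

\begin{defn}
\label{def:Hecke}
A \emph{Hecke sheaf} is an ind-object $\sF$ of $\PP_{L\subset J}$ with endomorphisms $\epsilon_\lambda$ of $V_\lambda*\sF$, for all dominant $\lambda\in\Lambda_J^0$, satisfying the following conditions.
\begin{enumerate}
\item[(H1)] $\epsilon_\lambda$ is a projector onto $\sF\langle\lambda\rangle$.
\item[(H2)] On $(V_\lambda\otimes V_\mu)*\sF$ we have $\epsilon_{\lambda+\mu}\circ m=m\circ\epsilon_\lambda^{(1)}\circ\epsilon_\mu^{(2)}$. Here $\epsilon^{(2)}_\mu=V_\lambda*\epsilon_\mu$, and $\epsilon^{(1)}_\lambda$ is the conjugate of $V_\mu*\epsilon_\lambda$ by the flip $V_\lambda\otimes V_\mu\simeq V_\mu\otimes V_\lambda$.
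\item[(H3)] $\epsilon_\lambda$ commutes with all endomorphisms of $\sZ(V_\lambda)$, in particular with monodromy.
\end{enumerate}
Morphisms are required to commute with the $\epsilon_\lambda$. We denote by $\HH_{L\subset J}$ the category of Hecke sheaves of finite length.
\end{defn}

\subsection{Coherent description}

\begin{lem}
\label{lem:ind}
Let $(\fq,\bH)$ be $(\fp,\bP)$ or $(\fm,\bM)$. Then $\Perv_L(\fq,\bH)$ is the ind-completion of its subcategory of finitely generated objects. Its boundary objects are exactly the filtered colimits of finitely generated boundary objects.
\end{lem}

\begin{proof}
Perverse objects lie in a fixed range of degrees. Perverse cohomology commutes with uniformly bounded filtered colimits, and finitely generated objects are compact with respect to such colimits. Every bounded complex of modules is the filtered union of its finitely generated subcomplexes. Applying $\pH^0$ proves the first claim for $L=\varnothing$.

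Now let $N=\colim N_i$, with the $N_i$ finitely generated and perverse. Let $\varrho$ be either the sum of the functors \eqref{eq:rho} for $s\in L$, or restriction over $\Omega$. In both cases $\varrho$ is perverse t-exact, commutes with these colimits and preserves finite generation. If $\varrho(N)=0$, then by compactness $\varrho$ kills the image of $N_i\to N_j$ for $j\gg i$. So $N$ is a filtered colimit of finitely generated objects killed by $\varrho$. This gives the remaining claims.
\end{proof}

\begin{thm}
\label{thm:Hecke}
The category of Hecke sheaves is equivalent to $\Perv_L(\fm,\bM)$. Hecke sheaves of finite length correspond to finitely generated objects, and negligible Hecke sheaves correspond to boundary objects.
\end{thm}

\begin{proof}
By Lemmas~\ref{lem:oblv} and~\ref{lem:ind} we may regard $\sF$ as an object of $\Perv_L(\fp,\bP)$.

\emph{Step 1.} The variety $\bP/\bM$ is the open cell in $\bG/\bP^-$, where $\bP^-$ is opposite to $\bP$. Hence
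\[
\sO(\bP/\bM)=\Bigl(\bigoplus_\lambda V_\lambda\otimes\k(-\lambda)\Bigr)\Big/(v_\lambda-1)
\]
as $\bP$-algebras. (This is the algebra behind the Gaitsgory sheaf; see \cite[Remark~7.1]{RS}.) A projector as in (H1) is the same as a map $V_\lambda\otimes\k(-\lambda)\otimes\sF\to\sF$ under which $v_\lambda$ acts as the identity. Condition (H2) is associativity of these maps. So (H1) and (H2) together say that $\sF$ is an $\sO(\bP/\bM)$-module.

\emph{Step 2.} The restriction functor $\sC_L(\fp,\bP)\to\sC_L(\fp,\bM)$ has right adjoint $\Ind_\bM^\bP$. Since $\bU$ acts trivially on $\fp/\fu$, we have $\Ind_\bM^\bP N\simeq\sO(\bU)\otimes N$ as complexes on $\tN_J$. Both functors are therefore conservative and perverse t-exact, and they detect boundary objects. The associated monad is $\sO(\bP/\bM)\otimes(-)$. By the Barr--Beck theorem, $\Ind_\bM^\bP$ identifies $\Perv_L(\fp,\bM)$ with the category of pairs $(\sF,\epsilon)$ satisfying (H1) and (H2).

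Explicitly, if $\sF=\Ind_\bM^\bP N$ then $V_\lambda\otimes\sF=\Ind_\bM^\bP(V_\lambda\otimes N)$. The endomorphism $\epsilon_\lambda$ is induced by the $\bM$-equivariant projector $p_\lambda$ of $V_\lambda$ onto $\k v_\lambda$, which is the top weight space for $\eta$.

\emph{Step 3.} We claim that (H3) holds if and only if the action map $a:\fu^*\otimes N\to N$ vanishes. Here $\fu^*$ consists of the linear forms on $\fn$ that vanish on $\fn\cap\fm$.

Assume (H3). By Theorem~\ref{thm:Be}(3), $p_\lambda$ commutes on $V_\lambda\otimes N$ with the tautological endomorphism $\tau$, whose value at $\xi\in\fn$ is the action of $\xi$ on $V_\lambda$. Since $\fn v_\lambda=0$, we get $p_\lambda\tau=\tau p_\lambda=0$. The map $p_\lambda\tau$ is the composition
\[
V_\lambda\otimes N\to\k(\lambda)\otimes\fu^*\otimes N\xrightarrow{a}\k(\lambda)\otimes N ,
\]
whose first arrow comes from $v\mapsto(\xi\mapsto p_\lambda(\xi v))$. If $\lambda$ is very ample on $\bG/\bP^-$, then $V_\lambda\to\k(\lambda)\otimes\fu^*$ is surjective. Its kernel is an $\bM$-module, so the first arrow is an epimorphism of perverse objects. Thus $a=0$.

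For the converse, let $i:\fn\cap\fm\to\fn$ be the inclusion. The functor $i_*:\sC_L(\fm,\bM)\to\sC_L(\fp,\bM)$ is conservative and perverse t-exact, with left adjoint $i^*$. The Koszul resolution filters $i_*i^*N$ by the objects $\bigwedge^k\fu^*\otimes N[k]$. For $N$ perverse this gives
\begin{equation}
\label{eq:coker}
i_*\,\pH^0(i^*N)\simeq\operatorname{coker}(a),
\end{equation}
and the unit of adjunction is the quotient map. So the unit is invertible exactly when $a=0$. This holds for $N=i_*N'$, so by conservativity the counit is always invertible. Hence $i_*$ identifies $\Perv_L(\fm,\bM)$ with the full subcategory on which $a=0$.

Finally, an endomorphism of $\sZ(V_\lambda)$ acts through a $\bB$-equivariant map $\fn\to\End(V_\lambda)$. The cocharacter $\eta$ fixes $\fn\cap\fm$ pointwise, so the values of this map on $\fn\cap\fm$ commute with $p_\lambda$. Thus (H3) holds for $N=i_*N'$, and the claim is proved.

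\emph{Step 4.} We have shown that $\Ind_\bM^\bP\circ\,i_*$ is an equivalence from $\Perv_L(\fm,\bM)$ to Hecke sheaves. The finitely generated objects of $\Perv_L(\fm,\bM)$ form a category of finite length (\S\ref{ss:perverse-modules}). By Lemma~\ref{lem:ind} they are therefore exactly the objects of finite length. The last assertion follows from Lemma~\ref{lem:ind} and Proposition~\ref{prop:negligible}.
\end{proof}

Taking $L=\varnothing$ gives Theorem~\ref{thm:dual}(2). Combining Theorem~\ref{thm:Hecke} with Corollary~\ref{cor:quotient} gives the second equivalence in Theorem~\ref{thm:main}.

\section{Representations of the dual Lie algebra}
\label{sec:Lie}

\subsection{Statement}

We now assume that $\operatorname{char}\k=\ell$. The following proposition, applied to $(e+\fu,\bZ\bU)$ and to $(\{e\},\bZ)$, completes the proof of Theorem~\ref{thm:main}. Its case $(Y,\bH)=(\fn,\bB)$ is contained in \cite[Theorem~1.7]{Lo}.

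\begin{prop}
\label{prop:Morita}
Let $\bH\subset\bP_L$ be a smooth closed subgroup, and let $Y\subset\fu_L$ be an $\bH$-stable closed subscheme. Then $\fmod^\bH(A_Y)\simeq\fmod_0(\sU_Y,\dot H)$.
\end{prop}

\subsection{Localization}

The algebra $\sU\otimes_{\sO(\fg)}\sO(\fg^\wedge)$ is a product of factors $\sU^\lambda$ indexed by the integral Harish-Chandra characters. We use the following results of \cite{BMR,BM}, which are recalled in \cite[\S\S 2.1--2.2]{Lo}.
\begin{enumerate}
\item[(L1)] $\sU^{-\check\rho}$ is an Azumaya algebra of rank $\ell^{2\#\Phi^+}$ on $\fg^\wedge$. Its pullback to $\tg^\wedge$ is the corresponding algebra $\mathscr D^{-\check\rho}$ of crystalline differential operators \cite[Proposition~5.2.1]{BMR}. We also have $R\Gamma(\mathscr D^0)=\sU^0$.
\item[(L2)] Twisting $\mathscr D^{-\check\rho}$ by the ample line bundle attached to $\check\rho$ gives a $\dot G$-equivariant Morita $(\mathscr D^0,\pi^*\sU^{-\check\rho})$-bimodule $\sS$. The differential of the action of $\dot G$ on $\sS$ is the commutator action.
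\item[(L3)] After completion at $0\in\fg$, the algebra $\sU^{-\check\rho}$ splits, so $\sS$ gives a splitting bundle $\sS'$ for $\mathscr D^0$. This bundle has the same indecomposable summands as the completion of $\sE$ \cite[Lemma~2.4]{Lo}.
\end{enumerate}

Sources differ on whether (L3) involves $\sE$ or its dual. With our conventions it is $\sE$, for the following reason. On the zero section, $\sS'$ restricts to $\mathrm{Fr}_*\sO\otimes\sO(-\check\rho)$. So the sheaf $K=\sO_{\bG/\bB}(\check\rho)$ satisfies $R\Gamma(\sS'\otimes K)=\k$. If $\sS'$ matched $\sE^\vee$, Lemma~\ref{lem:estimate}(2) would give $\delta_sK\in D^{\le0}$ for $s\in S$. But $\delta_sK\simeq K[-1]$ by \eqref{eq:triangles}.

\subsection{Proof of Proposition~\ref{prop:Morita}}

Consider $R\Hom(\sE,\sS)$, a $\dot G$-equivariant complex of $(\sU^0,A\otimes_{\sO(\fg)}\sU^{-\check\rho})$-bimodules. By (L3), after completion at $0$ it is a Morita bimodule concentrated in degree $0$. The locus in $\fg^\wedge$ where this property fails is closed and $\bG$-stable. Since $0$ lies in every nilpotent orbit closure, this locus does not meet $\sN$. We obtain a Morita bimodule $\mathsf B$ over $\sN$. The group $\dot G$ acts on $\sE$ through $\bG$, so by (L2) the differential of its action on $\mathsf B$ is the commutator action.

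Next we split $\sU^{-\check\rho}$ over $\fu_L$. Let $\Sigma_L$ be the simple $\dot P_L$-module of highest weight $(\ell-1)\check\rho$. It is a Steinberg module for the Levi factor, of dimension $\ell^{\#\Phi_L^+}$. Let $\Sigma$ be the $\sU$-module induced from the $\mathrm{Lie}(\dot P_L)$-module $\Sigma_L$. It has Harish-Chandra character $-\check\rho$, and it is free of rank $\ell^{\#\Phi^+}$ over $\sO(\fu_L)$. By (L1) it is a splitting module. It is $\dot P_L$-equivariant, and the two actions of $\mathrm{Lie}(\dot P_L)$ on it agree.

It follows that
\[
\mathsf Q=\mathsf B\otimes_{\sU^{-\check\rho}}\Sigma
\]
is a $\dot P_L$-equivariant Morita $(\sU^0_{\fu_L},A_{\fu_L})$-bimodule. The differential of the group action on $\mathsf Q$ is the left action of $\mathrm{Lie}(\dot P_L)$. Hence $N\mapsto\mathsf Q\otimes_AN$ is an equivalence from finitely generated $\dot H$-equivariant $A_Y$-modules to finitely generated $\dot H$-equivariant $\sU^0_Y$-modules.

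On $\mathsf Q\otimes_AN$, the difference between the two actions of $\mathrm{Lie}(\dot H)$ is induced by the differential of the action on $N$. It vanishes if and only if the Frobenius kernel of $\dot H$ acts trivially on $N$. Since $\dot H$ is smooth, this means that the action on $N$ factors through $\bH$. \qed

\end{document}
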